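\documentclass[12pt,a4paper,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\bb}{\mathbb B}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sM}{\mathscr M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\uu}{\mathsf u}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\ot}{\otimes}
\newcommand{\pa}{\partial}
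\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A syzygy theorem for commuting row contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pure row contraction of $n$ commuting operators is a quotient of a free module, that is, of a multiple of the Drury--Arveson space. Iterated dilation produces a free resolution, which for $n\geq 2$ terminates only in trivial cases. The syzygy problem asks whether some other exact free resolution is finite.

We show that there always is one of length at most $2n$. The proof consists of two results:

1) A renormed Koszul complex resolves the kernel of the characteristic function.

2) Each term of that complex has a free resolution of length $n$, obtained by localizing it over an auxiliary ball.

No grading or finite generation is assumed. The theorem covers all invariant subspaces of the Drury--Arveson space and the Bergman spaces of all open subsets of the ball.
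\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Hilbert's syzygy theorem provides every module over a polynomial ring with a free resolution of finite length. This paper proves a counterpart for $n$-tuples $T=(T_1,\ldots,T_n)$ of commuting operators on a Hilbert space $\sH$. The method resembles the analytic localization of Kaad and Nest \cite[Sections 7 and 8]{KaNe}. They tensor a commuting tuple with the coordinate tuple of an auxiliary Bergman space and form the Koszul complex of the difference, in order to isolate the index at one point of the spectrum. Here a localization by a de Rham complex is carried out at all points of the ball simultaneously, with bounds that are uniform up to the boundary.

The resolution we are after is exact in the algebraic sense, so all its maps have closed range. It is built in two steps:
\begin{enumerate}
\item A Koszul resolution of the second syzygy of $\sH$ by Hilbert modules that are not yet free.
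\item A localization theorem, which resolves each of these by free modules.
\end{enumerate}

To state the results we need some terminology. A \emph{Hilbert module} is a separable Hilbert space with a commuting $n$-tuple of bounded operators, and a \emph{module map} is a bounded intertwining operator. The tuple $T$ is a \emph{pure row contraction} if
\[
\sum_j T_jT_j^*\leq 1\qquad\text{and}\qquad \sum_{j_1,\ldots,j_m}T_{j_1}\cdots T_{j_m}T_{j_m}^*\cdots T_{j_1}^*\longrightarrow 0\ \text{ strongly}.
\]
The basic example is the coordinate tuple $S$ on the Drury--Arveson space $F$, whose reproducing kernel on the unit ball $\bb\subset\cc^n$ is $(1-\langle z,w\rangle)^{-1}$. The modules $F\ot E$, with $E$ a Hilbert space, are called \emph{free}. The module maps between them are the operator valued multipliers.

\begin{theorem}\label{t:main}
Let $T$ be a commuting pure row contraction on $\sH$. Then there is an exact sequence of module maps
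\[
0\to F\ot E_{2n}\to\cdots\to F\ot E_1\to F\ot E_0\to\sH\to 0 .
\]
\end{theorem}

For $n=1$ the Sz.-Nagy--Foias model is a resolution of length one. For general $n$, repeated use of the dilation theorem \cite{MuVa,Arv98} gives a resolution by partially isometric multipliers, which was studied by Greene \cite{Gre}. Douglas, Foias and Sarkar \cite{DFS} proved that for $n\geq2$ a finite resolution of that kind must be trivial. This leaves the problem of finding a finite resolution by arbitrary module maps, which to our knowledge was open for every $n\geq 2$.

The closest positive result is Arveson's \cite{Arv04}. He obtains finite resolutions for modules that are graded and finitely generated, and each range is only required to be dense in the next kernel. Finite resolutions by other types of modules were constructed for monomial quotients in \cite{DJTY}. Theorem \ref{t:main} needs neither of Arveson's hypotheses and gives closed ranges. In return, the spaces $E_j$ are allowed to be infinite dimensional.

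The theorem also says something about the infinite resolutions of dilation theory: they eventually split.

\begin{cor}\label{c:split}
Let $\cdots\to F_2\xrightarrow{\Theta_2}F_1\xrightarrow{\Theta_1}F_0\to\sH\to0$ be any exact free resolution of a commuting pure row contraction. For each $j>2n$ there is a multiplier $\Psi_j$ with $\Theta_j\Psi_j\Theta_j=\Theta_j$.
\end{cor}

If the spectrum of $T$ lies in the open ball, the Koszul complex of $S\ot1-1\ot T$ on $F\ot\sH$ is already a free resolution. This use of the diagonal goes back to Taylor \cite{Tay}. The difficulty is that the complex need not be exact when the spectrum meets the sphere. We replace its two lowest terms by the defect spaces $\cD_*$ and $\cD$ of $T$, and we change the norms of the others.

\begin{theorem}\label{t:steps}
Let $n\geq2$. The terms of degree $k\geq 2$ of the Koszul complex of $S\ot1-1\ot T$ have completions $K_k$ which fit into an exact sequence of Hilbert modules
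\[
0\to K_n\to\cdots\to K_2\to F\ot\cD\to F\ot\cD_*\to\sH\to0 .
\]
Each $K_k$ has a free resolution of length $n$.
\end{theorem}

The norm of $K_k$ involves a strictly positive power of the distance between $z$ and $T$. This makes $K_k$ a convergent sum of free pieces, one for each point of an auxiliary ball, in the manner of the $J$-method of real interpolation. The relations among the pieces are described by the holomorphic de Rham complex of that ball.

\medskip

Section \ref{s:prel} contains the dilation theory and the estimates on the ball that we need.

The second syzygy is identified in Section \ref{s:second}.

Section \ref{s:norms} introduces the new norms, and Section \ref{s:koszul} proves that the Koszul complex is exact for them.

A Poincar\'e lemma with operator weights is proved in Section \ref{s:poincare}.

It is used for the analytic localization in Section \ref{s:local}.

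The syzygy theorem follows in Section \ref{s:main}, and Section \ref{s:ex} gives examples.

\section{Preliminaries}\label{s:prel}
\noindent\emph{From now on $T$ is a commuting pure row contraction on $\sH$. Constants in $\ls$ and $\approx$ depend only on $n$ and on numerical parameters such as exponents. They never depend on $T$, on points of $\bb$, or on the functions being estimated.}

\subsection{Free modules}
Regard $T$ as an operator $\sH^n\to\sH$, and a point $z$ as the row operator $(z_1,\ldots,z_n)\colon\sH^n\to\sH$. Put $D=(1-T^*T)^{1/2}$ and $D_*=(1-TT^*)^{1/2}$, and let $\cD$ and $\cD_*$ be the closures of their ranges. The \emph{characteristic function} of $T$ is
\[
\Theta(z)=-T+D_*(1-zT^*)^{-1}zD\colon\cD\to\cD_* .
\]

\begin{theorem}[\cite{Arv98,BES}]\label{t:char}
There is a coisometric module map $\pi\colon F\ot\cD_*\to\sH$, and $\Theta\colon F\ot\cD\to F\ot\cD_*$ is a partially isometric module map with range $\Ker\pi$.
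\end{theorem}

\begin{theorem}[Commutant lifting, \cite{BTV}]\label{t:lift}
Let $\sM$ be a closed submodule of $F\ot E'$. Every module map $F\ot E\to(F\ot E')/\sM$ lifts to a module map $F\ot E\to F\ot E'$.
\end{theorem}

Call a Hilbert module \emph{admissible} if some free module maps onto it. A closed submodule of a free module carries a pure row contraction, so it is admissible by Theorem \ref{t:char}. Taking preimages, we see that closed submodules of admissible modules are admissible.

\begin{lemma}\label{l:hom}
Let $0\to\sM'\to\sM\to\sM''\to0$ be exact, with $\sM$ admissible.
\begin{enumerate}
\item Every module map from a free module to $\sM''$ lifts to $\sM$.
\item If $\sM'$ and $\sM$ have free resolutions of lengths at most $m$ and $m+1$, then $\sM''$ has one of length at most $m+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A surjection $F\ot E'\to\sM$ identifies $\sM''$, up to similarity, with a quotient of $F\ot E'$. So (1) follows from Theorem \ref{t:lift}. For (2), use (1) to lift $\sM'\to\sM$ to a chain map of resolutions, and take the mapping cone.
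\end{proof}

\subsection{Holomorphic functions on the ball}
\begin{notation}
For $z,w\in\bb$ put
\[
Z_w(z)=1-\langle z,w\rangle,\quad \varrho(z,w)=|Z_w(z)|,\quad \delta_z=1-|z|^2,\quad \Delta(z,w)=\frac{\varrho(z,w)^2}{\delta_z\delta_w}.
\]
The Bergman distance is normalized by $\Delta=\cosh^2(\dist)$, and $d\tau=\delta^{-n-1}d\mathrm{vol}$ is the invariant measure.
\end{notation}

The function $\varrho^{1/2}$ satisfies the triangle inequality \cite[Proposition 5.1.2]{Rud}. We will use this freely, together with
\begin{equation}\label{eq:geo}
\delta_z\leq2\varrho(z,w),\qquad |z-w|^2\leq2\varrho(z,w)\leq4\Delta(z,w)\delta_w,\qquad \varrho(x,z)\ls\Delta(z,w)\varrho(x,w).
\end{equation}
By invariance,
\begin{equation}\label{eq:schur}
\sup_z\int_\bb\Delta(z,w)^{-t}\,d\tau(w)<\infty\qquad(t>n).
\end{equation}

For an integer $\nu\geq1$, let $\|\cdot\|_\nu$ be the norm of the space with reproducing kernel $(1-\langle z,w\rangle)^{-\nu}$. We use it also for vector valued functions. Thus $\|\cdot\|_1$ is the norm of $F$. If $f$ is homogeneous of degree $m$, then
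\begin{equation}\label{eq:hom}
\|f\|_\nu^2=\frac{m!}{(\nu)_m}\|f\|_1^2\approx(m+1)^{1-\nu}\|f\|_1^2,\qquad\sum_j\|\pa_jf\|_1^2=m^2\|f\|_1^2,
\end{equation}
where $(\nu)_m=\nu(\nu+1)\cdots(\nu+m-1)$. Hence for all $f$,
\begin{equation}\label{eq:der}
\|f\|_\nu\approx\|f\|_{\nu+2}+\sum_j\|\pa_jf\|_{\nu+2}.
\end{equation}
For $\nu>n$, $\|\cdot\|_\nu$ is the norm of $L^2_\nu$, the $L^2$-space of the probability measure proportional to $\delta^\nu d\tau$. We write $P_\nu$ for the orthogonal projection of $L^2_\nu$ onto the holomorphic functions.

\begin{lemma}\label{l:hardy}
If $|\beta|\leq l$, then $\|Z_\mu^{|\beta|-l}\pa^\beta f\|_{2l+1}\ls\|f\|_1$ for all $\mu\in\bb$.
\end{lemma}
\begin{proof}
By \eqref{eq:der} it suffices to prove $\|Z_\mu^{-1}f\|_{\nu+2}\ls\|f\|_\nu$. Let $a_i$ be the $F$-norm of the part of $f$ of degree $i$. Multiplication by $\langle z,\mu\rangle$ is a contraction on $F$, so the part of $Z_\mu^{-1}f$ of degree $m$ has $F$-norm at most $\sum_{i\leq m}a_i$. Now apply \eqref{eq:hom} and Hardy's inequality
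\[
\sum_m(m+1)^{-1-\nu}\Big(\sum_{i\leq m}a_i\Big)^2\ls\sum_m(m+1)^{1-\nu}a_m^2.\qedhere
\]
\end{proof}

Put $W_\mu=Z_\mu(T)=1-\sum_j\bar\mu_jT_j$. Its real powers are defined by the binomial series.

\begin{lemma}\label{l:W}
For $r\geq0$ we have $\|W_\mu^r\|\ls1$ and $\|W_\mu^{-r}\|\ls\delta_\mu^{-r}$. Moreover, for real $r$,
\[
\|(\mu_j-T_j)W_\mu^{-1/2}\|\ls1,\qquad\|W_\eta^rW_\mu^{-r}\|\ls\Delta(\eta,\mu)^{|r|+n}.
\]
\end{lemma}
\begin{proof}
The first two bounds follow from von Neumann's inequality for one contraction. Suppose that $|\pa^\alpha\phi|\leq C|Z_\mu|^{-|\alpha|}$ on $\bb$ for $|\alpha|\leq n$. Then \eqref{eq:der}, the Leibniz rule and Lemma \ref{l:hardy} give
\[
\|\phi f\|_1\ls\sum_{|\alpha|\leq n}\|\pa^\alpha(\phi f)\|_{2n+1}\ls C\sum_{|\beta|\leq n}\|Z_\mu^{|\beta|-n}\pa^\beta f\|_{2n+1}\ls C\|f\|_1 .
\]
By \eqref{eq:geo}, this applies to $\phi=(\mu_j-z_j)Z_\mu^{-1/2}$ with $C\ls1$, and to $\phi=Z_\eta^rZ_\mu^{-r}$ with $C\ls\Delta(\eta,\mu)^{|r|+n}$. Finally $\|\phi(T)\|\leq\|\phi(S)\|$, since $\phi(T)\pi=\pi\phi(S)$.
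\end{proof}

\subsection{Moderate weights}
\begin{dfn}
A measurable family $(w_\zeta)_{\zeta\in\bb}$ of invertible operators is \emph{moderate}, with exponent $\kappa$, if $\|w_\zeta w_\eta^{-1}\|\ls\Delta(\zeta,\eta)^\kappa$. We write $w^{-*}$ for $(w^{-1})^*$.
\end{dfn}

The next lemma is an easy case of the weighted estimates of B\'ekoll\'e \cite{Bek}.

\begin{lemma}\label{l:proj}
If $w$ is moderate with exponent $\kappa$ and $\nu>2(\kappa+n)$, then $\|wP_\nu g\|_{L^2_\nu}\ls\|wg\|_{L^2_\nu}$.
\end{lemma}
\begin{proof}
Transfer $wP_\nu w^{-1}$ to $L^2(\tau)$ by multiplication with $\delta^{\nu/2}$. Its kernel then has norm $\ls\Delta^{\kappa-\nu/2}$. Apply \eqref{eq:schur} and Schur's test.
\end{proof}

\section{The second syzygy}\label{s:second}
\noindent\emph{Until the end of Section \ref{s:local} we assume that $n\geq2$.}

\begin{notation}
Let $\Lambda^k$ be the space of constant $k$-forms, with orthonormal basis $dz_I$. Let $\cP_k$ be the space of polynomials with values in $\sH\ot\Lambda^k$. Write $d$ for the exterior derivative, and $\iota_z$ and $\iota$ for the contractions with $\sum z_j\pa_j$ and $\sum(z_j-T_j)\pa_j$. Thus $(\cP_\bullet,\iota)$ is the Koszul complex of $S\ot1-1\ot T$ on polynomials. The operators
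\[
N=\sum_jz_j\pa_j,\qquad L=\sum_jT_j\pa_j,\qquad R=N-L
\]
act on the coefficients of a form.
\end{notation}

On polynomials $R=e^{-L}Ne^L$. We can therefore define $\phi(R)=e^{-L}\phi(N)e^L$ for any function $\phi$ on the nonnegative integers. Cartan's formula reads $\iota d+d\iota=R+k$ on $\cP_k$. Hence, for $k\geq1$, the operators
\begin{equation}\label{eq:h}
h=(R+k+1)^{-1}d\colon\cP_k\to\cP_{k+1}\qquad\text{satisfy}\qquad \iota h+h\iota=1,\quad dh=0,
\end{equation}
where $h=(R+1)^{-1}d$ on $\cP_0$. Put $\cZ=\{u\in\cP_1:\iota u=0\}$ and $K_1=\Ker\Theta$. We identify $\sH\ot\Lambda^1$ with $\sH^n$.

\begin{prop}\label{p:second}
The map $u\mapsto Du$ sends $\cZ$ onto a dense subspace of $K_1$, and $\|Du\|_1^2=\frac12\|du\|_3^2$.
\end{prop}
\begin{proof}
For a $1$-form $u$ with homogeneous coefficients of degree $m$ we have
\begin{equation}\label{eq:hodge}
\|u\|_1^2=\|\iota_zu\|_1^2+\tfrac12\|du\|_3^2 .
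\end{equation}
Indeed, $d$ and $\iota_z$ are mutually adjoint for the Fock norm, whose square is $m!\|\cdot\|_1^2$ in degree $m$. Their anticommutator multiplies $u$ by $m+1$. Now use \eqref{eq:hom}.

Consider the unitary operator
\[
U=\begin{pmatrix}T^*&D\\ D_*&-T\end{pmatrix}\colon\sH\oplus\sH^n\to\sH^n\oplus\sH .
\]
Given $v=\sum v_m\in F\ot\cD$, define power series $x$ and $u$ by
\[
x_0=0,\qquad u_m=T^*x_m+Dv_m,\qquad x_{m+1}=\iota_zu_m .
\]
Then $U(x,v)=(u,\Theta v)$. In particular $\|x_{m+1}\|_1^2\leq\|x_m\|_1^2+\|v_m\|_1^2$. By linearity of the recursion, for $l>m$,
\[
\|x_l\|_1\leq\|(zT^*)^{l-m}x_m\|_1+\Big(\sum_{i\geq m}\|v_i\|_1^2\Big)^{1/2}.
\]
For fixed $m$ the first term tends to zero, because $S$ is a row contraction and $T$ is pure. Hence $\|x_l\|_1\to0$.

If $v\in K_1$, unitarity and \eqref{eq:hodge} give
\[
\|x_m\|_1^2+\|v_m\|_1^2=\|x_{m+1}\|_1^2+\tfrac12\|du_m\|_3^2 .
\]
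Summing over $m$, we see that $v\mapsto du/\sqrt2$ is an isometry from $K_1$ into the $\|\cdot\|_3$-closure of the closed polynomial $2$-forms.

Conversely, let $u\in\cZ$. Then $U^*(u,0)=(Tu,Du)=(\iota_zu,Du)$. So $v=Du$ belongs to $K_1$, and the recursion for $v$ returns $u$. Every closed $\omega\in\cP_2$ equals $du$ for $u=\iota(R+2)^{-1}\omega\in\cZ$. Thus $D\cZ$ is dense in $K_1$.
\end{proof}

\section{Norms adapted to the diagonal}\label{s:norms}
\noindent\emph{In this section $f$ is a polynomial with values in $\sH$ or in $\sH\ot\Lambda^k$. The parameters $\nu\geq1$ and $2s\geq0$ are integers.}

\begin{lemma}\label{l:accr}
If $r>\nu/2$ and $r'\in\mathbb R$, then $\|(R+r')f\|_\nu\ls\|(R+r)f\|_\nu$.
\end{lemma}
\begin{proof}
Let $f_m$ be the homogeneous parts of $f$. Since $T$ is a row contraction, \eqref{eq:hom} gives $\|Lf_m\|_\nu^2\leq m(m+\nu-1)\|f_m\|_\nu^2$. Therefore
\[
|\langle Lf_m,f_{m-1}\rangle_\nu|\leq\tfrac m2\|f_m\|_\nu^2+\tfrac{m-1+\nu}2\|f_{m-1}\|_\nu^2 .
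\]
Summation yields $\operatorname{Re}\langle Rf,f\rangle_\nu\geq-\frac\nu2\|f\|_\nu^2$. So $\|(R+r)f\|_\nu\geq(r-\frac\nu2)\|f\|_\nu$, and the lemma follows.
\end{proof}

\begin{dfn}
Put $g_{c,s}(x)=\Gamma(x+c+s)/\Gamma(x+c)$. For an integer $c>\nu/2+s$ let
\[
\|f\|_{\nu,s}=\|g_{c,s}(R)f\|_{\nu+2s}.
\]
\end{dfn}

We have $(x+c)g_{c+1,s}(x)=(x+c+s)g_{c,s}(x)$. By Lemma \ref{l:accr}, different choices of $c$ therefore give equivalent norms. Also $\|\cdot\|_{\nu,0}=\|\cdot\|_\nu$. Operators of the form $g_{c,s}(R)$ are known from the factorization of $R$-matrices \cite{Der}.

The operator $A_c=1-(N+c)^{-1}L$ is unipotent on polynomials, so its real powers are defined by the binomial series.

\begin{lemma}\label{l:gamma}
We have $g_{c,s}(R)=g_{c,s}(N)A_c^s$. Consequently $\|f\|_{\nu,s}\approx\|A_c^sf\|_\nu$.
\end{lemma}
\begin{proof}
From $L\phi(N)=\phi(N+1)L$ we get $\phi(R)=\sum_j\frac{(-1)^j}{j!}(\nabla^j\phi)(N)L^j$, where $\nabla$ is the forward difference. We also get $((N+c)^{-1}L)^j=(N+c)_j^{-1}L^j$. The identity follows because $\nabla^jg_{c,s}(x)=j!\binom sjg_{c,s}(x)/(x+c)_j$. For the norms, use $g_{c,s}(m)\approx(m+1)^s$ and \eqref{eq:hom}.
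\end{proof}

Below, $W^sf$ denotes the function $\zeta\mapsto W_\zeta^sf(\zeta)$.

\begin{prop}\label{p:norms}
The following hold.
\begin{enumerate}
\item $\|f\|_{\nu,s}\approx\|f\|_{\nu+2,s}+\sum_j\|\pa_jf\|_{\nu+2,s}$.
\item $\|f\|_{\nu,s}\approx\|(N+c)f\|_{\nu+2,s}$ for every integer $c>\nu/2+s$.
\item $\|(R+r)f\|_{\nu+2,s}\ls\|f\|_{\nu,s+1}$, and the two sides are equivalent if $r>\nu/2+s+1$.
\item $\|f\|_{\nu,s}\approx\|W^sf\|_{L^2_\nu}$ when $\nu$ is large in terms of $s$ and $n$.
\item Let $\phi(z)=\phi_0+\sum z_j\phi_j$, where the $\phi_j$ are operators of norm $\ls1$ commuting with $T$. Let $r\in\{\frac12,1\}$ and suppose that $\|\phi(\zeta)W_\zeta^{-r}\|\ls1$ on $\bb$. Then $\|\phi f\|_{\nu,s}\ls\|f\|_{\nu,s+r}$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from \eqref{eq:der} and $\pa_jg_{c,s}(R)=g_{c+1,s}(R)\pa_j$. Part (2) follows from Lemma \ref{l:gamma} and $(N+c)A_c=A_{c+1}(N+c)$. Part (3) follows from Lemma \ref{l:accr} and $g_{c,s+1}(x)=(x+c+s)g_{c,s}(x)$.

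For (4), note that $P_\nu(\bar\zeta_jf)=(N+\nu)^{-1}\pa_jf$, and that this operator is the adjoint of multiplication by $z_j$. Expanding the binomial series gives $A_\nu^{\pm s}f=P_\nu(W^{\pm s}f)$. Thus $\|A_\nu^sf\|_\nu\leq\|W^sf\|_{L^2_\nu}$. The reverse estimate follows from $f=P_\nu(W^{-s}A_\nu^sf)$ and Lemma \ref{l:proj}, since $W^s$ is moderate by Lemma \ref{l:W}.

For (5), let $l$ be large. By (1), (4) and the Leibniz rule,
\[
\|\phi f\|_{\nu,s}\ls\sum_{|\alpha|\leq l}\|W^{s+r}\pa^\alpha f\|_{L^2_{\nu+2l}}+\sum_{|\alpha|\leq l-1}\|W^s\pa^\alpha f\|_{L^2_{\nu+2l}}.
\]
Since $\|W_\zeta^{-r}\|\ls\delta_\zeta^{-1}$, the terms of the second sum are $\ls\|W^{s+r}\pa^\alpha f\|_{L^2_{\nu+2l-2}}$. By (1) and (4), both sums are $\ls\|f\|_{\nu,s+r}$.
\end{proof}

\section{The Koszul resolution}\label{s:koszul}
\begin{dfn}
For $2\leq k\leq n$, let $K_k$ be the completion of $\cP_k$ in the norm
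\[
\|g\|_{K_k}^2=\|g\|_{1,k/2}^2+\|dg\|_{3,(k-1)/2}^2 .
\]
\end{dfn}

\begin{theorem}\label{t:koszul}
The maps $\iota$, together with $D\iota$ in the last place, extend to an exact sequence of bounded operators
\[
0\to K_n\to\cdots\to K_2\to K_1\to0 .
\]
\end{theorem}
\begin{proof}
By Proposition \ref{p:second}, we may regard $K_1$ as the completion of $\cZ$ in the norm $\|du\|_{3,0}$. By Lemma \ref{l:W}, Proposition \ref{p:norms}(5) applies to $\phi=z_j-T_j$ with $r=\frac12$.

Let $k\geq1$, $s=(k-1)/2$ and $g\in\cP_{k+1}$. Then $\|\iota g\|_{1,k/2}\ls\|g\|_{1,(k+1)/2}$. By Cartan's formula and Proposition \ref{p:norms}(3),
\[
\|d\iota g\|_{3,s}\leq\|(R+k+1)g\|_{3,s}+\|\iota dg\|_{3,s}\ls\|g\|_{1,s+1}+\|dg\|_{3,s+1/2}\ls\|g\|_{K_{k+1}}.
\]
So $\iota$ is bounded.

Now let $u\in\cP_k$. We have $dhu=0$ and $k+1>\frac12+s+1$. Hence Proposition \ref{p:norms}(3) gives
\[
\|hu\|_{K_{k+1}}=\|(R+k+1)^{-1}du\|_{1,s+1}\approx\|du\|_{3,s}.
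\]
The contracting homotopy \eqref{eq:h} therefore extends to the completions.
\end{proof}

We next describe the norm of $K_k$ by a pointwise weight.

\begin{notation}
Fix $2\leq k\leq n$, and put $s=(k-1)/2$ and $V=\sH\ot\Lambda^k$. Write $\bar\zeta\wedge$ for exterior multiplication by $\sum\bar\zeta_jdz_j$. For $\zeta\neq0$, let $\Pi_\zeta$ be the orthogonal projection of $\Lambda^k$ onto $\bar\zeta\wedge\Lambda^{k-1}$, and put
\[
\vv_\zeta=W_\zeta^s(1-\Pi_\zeta)+W_\zeta^{s+1/2}\Pi_\zeta,\qquad\vv_0=1 .
\]
For an integer $l\geq2$ put $\gamma=2l+1$ and $J=(N+l+1)(N+l+2)\cdots(N+2l)$.
\end{notation}

By \eqref{eq:hom}, $J$ is an isomorphism from $F\ot V$ onto the holomorphic functions in $L^2_\gamma(V)$.

\begin{lemma}\label{l:point}
The weight $\vv$ is moderate, and $\|g\|_{K_k}\approx\|\vv Jg\|_{L^2_\gamma}$ for large $l$.
\end{lemma}
\begin{proof}
We have $\|\bar\zeta\wedge y\|=|\zeta|\,\|(1-\Pi_\zeta)y\|$ for $y\in V$. Treating $|\zeta|\leq\frac12$ and $|\zeta|>\frac12$ separately, we find
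\[
\|\vv_\zeta y\|\approx\|W_\zeta^{s+1/2}y\|+\|W_\zeta^s\,\bar\zeta\wedge y\| .
\]
By \eqref{eq:geo} and Lemma \ref{l:W},
\begin{equation}\label{eq:comm}
\|W_\zeta^s(\bar\zeta-\bar\eta)\wedge y\|\ls\Delta(\zeta,\eta)^{s+n+1/2}\|W_\eta^{s+1/2}y\| .
\end{equation}
These two estimates and Lemma \ref{l:W} show that $\vv$ is moderate.

Put $G=Jg$. Then
\[
P_\gamma(\bar\zeta\wedge G)=(N+\gamma)^{-1}dG=(N+l+2)\cdots(N+2l)\,dg .
\]
Parts (2) and (4) of Proposition \ref{p:norms} therefore give
\[
\|g\|_{1,s+1/2}\approx\|W^{s+1/2}G\|_{L^2_\gamma},\qquad\|dg\|_{3,s}\approx\|W^sP_\gamma(\bar\zeta\wedge G)\|_{L^2_\gamma}.
\]
The difference $\bar\zeta\wedge G-P_\gamma(\bar\zeta\wedge G)$ is obtained by integrating $(\bar\zeta-\bar\eta)\wedge G(\eta)$ against the kernel of $P_\gamma$. By \eqref{eq:comm} and the proof of Lemma \ref{l:proj}, its product with $W^s$ has norm $\ls\|W^{s+1/2}G\|_{L^2_\gamma}$. The lemma follows.
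\end{proof}

In particular, $K_k$ is the completion of $F\ot V$ in the weaker norm $\|\vv Jg\|_{L^2_\gamma}$. The free pieces have a similar description.

\begin{lemma}\label{l:free}
Let $a\in\mathbb N$ and let $l$ be large in terms of $a$. Then $\|Z_\mu^af\|_1\approx\|Z_\mu^aJf\|_{L^2_\gamma}$ for all $f\in F$ and $\mu\in\bb$.
\end{lemma}
\begin{proof}
We may assume that $f$ is a polynomial. Apply Proposition \ref{p:norms} with $\sH=\cc$ and $T=\mu$, so that $|W_\zeta|=|Z_\mu(\zeta)|$. By parts (2) and (4), the right side is equivalent to $\|f\|_{1,a}$. Part (5), applied $a$ times with $\phi=Z_\mu$ and $r=1$, gives $\|Z_\mu^af\|_1\ls\|f\|_{1,a}$.

Conversely, put $g=Z_\mu^af$. The Leibniz rule gives
\[
|Z_\mu^aJf|\ls\sum_{|\beta|\leq l}|Z_\mu|^{|\beta|-l}|\pa^\beta g|,
\]
and Lemma \ref{l:hardy} applies.
\end{proof}

\section{A weighted Poincar\'e lemma}\label{s:poincare}
\noindent\emph{The integer $k$ remains fixed, and $s=(k-1)/2\geq\frac12$. Differential forms in this section are holomorphic forms in an auxiliary variable $\mu\in\bb$, measured in the Bergman metric. Their exterior derivative is written $d_\mu$.}

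\begin{notation}
Let $G_\mu$ be the positive operator on $\Lambda^k$ with $\|G_\mu y\|^2=\delta_\mu\|y\|^2+\|\bar\mu\wedge y\|^2$. Thus $G_\mu=1-\Pi_\mu+\delta_\mu^{1/2}\Pi_\mu$ for $\mu\neq0$. By \eqref{eq:geo} and Lemma \ref{l:W}, the family
\[
\uu_\mu=\delta_\mu^{s-k}W_\mu^kG_\mu
\]
is moderate, with an exponent $\kappa$ that depends only on $n$. Fix an integer $a>\kappa+n$ and put
\[
\ww_\mu(\zeta)=\big(Z_\mu(\zeta)/\delta_\mu\big)^a\,\uu_\mu .
\]
\end{notation}

By \eqref{eq:geo}, $\ww_\mu(\zeta)$ is moderate in each variable, uniformly in the other.

Fix $\zeta=|\zeta|e\neq0$, and choose the integer $m\geq0$ with $2^{-m-1}<1-|\zeta|\leq2^{-m}$. For $0\leq j\leq m$ put
\[
o_j=(1-2^{-j})e,\qquad\ww_j=\ww_{o_j}(\zeta).
\]
The points $o_j$ are uniformly separated, and $\delta_{o_j}\approx\varrho(o_j,\zeta)\approx2^{-j}$. Along this ray the weights are functions of the single contraction $\ell=\sum\bar e_jT_j$.

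\begin{lemma}\label{l:ray}
For $y\in V$ we have $\sum_j\|\ww_j^{-*}y\|^2\approx\|\vv_\zeta^{-*}y\|^2$. Moreover, there are rational functions $\psi_0,\ldots,\psi_m$ with sum $1$ and the following properties. If $C_0,\ldots,C_m$ are matrices of norm $\ls1$, then
\[
\Big\|\sum_j\psi_j(\ell)\ot C_j\Big\|\ls1 .
\]
If in addition $C_j=0$ unless $i'$ lies between $i$ and $j$, up to a bounded error, then
\[
\Big\|\sum_j\ww_{i'}\psi_j(\ell)\ww_i^{-1}\ot C_j\Big\|\ls2^{-|i-i'|/2}.
\]
\end{lemma}
\begin{proof}
We work separately on the ranges of $1-\Pi_\zeta$ and $\Pi_\zeta$, where we put $\sigma=s$ and $\sigma=s+\frac12$ respectively. There $\ww_j=\omega_j(\ell)$ and $\vv_\zeta=v(\ell)$ for scalar functions that are holomorphic and zero free near the closed unit disc. By von Neumann's inequality for matrix valued functions, it is enough to estimate these at a point $u$ of the disc.

Choose an integer $p\in[0,m]$ with $2^{-p}\approx2^{-m}+|1-u|$. Recall that $|1-ru|\approx(1-r)+|1-u|$ for $0\leq r\leq1$. It follows that
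\[
|v(u)|\approx2^{-p\sigma},\qquad|\omega_j(u)|\approx2^{-j\sigma}(1+2^j|1-u|)^k\approx2^{-p\sigma}\theta(j-p),
\]
where $\theta(t)=\max(2^{-\sigma t},2^{(k-\sigma)t})$. The function $\log_2\theta$ decreases up to $0$ and increases after $0$, and both slopes have absolute value between $\frac12$ and $k$.

Put $\Psi(x)=\big(1-(x/(1+x))^{k+1}\big)^{k+1}$. For $\operatorname{Re}x\geq0$ we have $|\Psi(x)|\ls(1+|x|)^{-k-1}$ and $|1-\Psi(x)|\ls|x|^{k+1}$. Set
\[
\Psi_0=1,\qquad\Psi_j(u)=\Psi(2^j(1-u))\quad(1\leq j\leq m),\qquad\Psi_{m+1}=0,
\]
and let $\psi_j=\Psi_j-\Psi_{j+1}$. Then $\sum\psi_j=1$. Using the first bound on $\Psi$ for $j\geq p$ and the second for $j<p$, we get
\begin{equation}\label{eq:psi}
|\psi_j(u)|\ls2^{-(k+1)|j-p|}.
\end{equation}
This proves the first operator estimate.

The sums $\sum_j|v/\omega_j|^2$ and $\sum_j|\omega_j\psi_j/v|^2$ are bounded. The first gives $\sum_j\|\ww_j^{-*}y\|^2\ls\|\vv_\zeta^{-*}y\|^2$. The second gives the reverse estimate, because
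\[
\vv_\zeta^{-*}y=\sum_j\big(\ww_j\psi_j(\ell)\vv_\zeta^{-1}\big)^*\ww_j^{-*}y .
\]

Finally, suppose that $C_j\neq0$, and let $i''$ be the integer between $i$ and $p$ that is nearest to $i'$. Then $|i'-i''|\leq|j-p|+O(1)$. Hence
\[
\frac{\theta(i'-p)}{\theta(i-p)}\leq2^{k|i'-i''|}\,2^{-|i-i''|/2}\ls2^{(k+1/2)|j-p|}\,2^{-|i-i'|/2}.
\]
Multiply by \eqref{eq:psi} and sum over $j$.
\end{proof}

\begin{lemma}\label{l:cone}
For $o\in\bb$ and $q\geq1$ there is an operator $h_o$ from holomorphic $q$-forms to holomorphic $(q-1)$-forms such that $d_\mu h_o\omega=\omega$ whenever $d_\mu\omega=0$. It has the form
\[
(h_o\omega)(\mu)=\int_\bb k_o(\mu,\eta)\omega(\eta)\,d\tau(\eta),
\]
where the matrix $k_o(\mu,\eta)$ has norm $\ls1$ and vanishes unless
\begin{equation}\label{eq:supp}
\varrho(o,\eta)\varrho(\eta,\mu)\ls\delta_\eta\,\varrho(o,\mu).
\end{equation}
\end{lemma}
\begin{proof}
Let $h_0$ be the usual radial homotopy,
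\[
(h_0\omega)_\mu(\xi_2,\ldots,\xi_q)=\int_0^1\omega_{t\mu}(\mu,t\xi_2,\ldots,t\xi_q)\,dt .
\]
Let $h_o$ be its conjugate by the involution of $\bb$ that exchanges $0$ and $o$. The maps $\mu\mapsto t\mu$ do not increase the Bergman metric. So $(h_o\omega)(\mu)$ is an arc length integral, over the geodesic from $o$ to $\mu$, of uniformly bounded matrices applied to $\omega$.

Express each value of $\omega$ by the mean value formula over the Bergman ball of radius one about that point. This formula is transported from the origin by an automorphism, so its kernel is uniformly bounded. A geodesic has length at most $2$ inside such a ball. We thus obtain a bounded kernel $k_o$, which vanishes unless $\eta$ is within distance one of the geodesic. For such $\eta$,
\[
\dist(o,\eta)+\dist(\eta,\mu)\leq\dist(o,\mu)+2 .
\]
Hence $\Delta(o,\eta)\Delta(\eta,\mu)\ls\Delta(o,\mu)$, which is \eqref{eq:supp}.
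\end{proof}

For a $V$-valued holomorphic form $\omega$ put
\[
\|\omega\|_\zeta^2=\int_\bb\|\ww_\mu(\zeta)^{-*}\omega(\mu)\|^2\,d\tau(\mu),
\]
and in positive degree put $H_\zeta\omega=\sum_j\psi_j(\ell)^*h_{o_j}\omega$.

\begin{prop}\label{p:poincare}
The following hold uniformly in $\zeta$.
\begin{enumerate}
\item For a constant function $y\in V$ we have $\|y\|_\zeta\approx\|\vv_\zeta^{-*}y\|$.
\item If $\omega$ is closed and has positive degree, then $d_\mu H_\zeta\omega=\omega$ and $\|H_\zeta\omega\|_\zeta\ls\|\omega\|_\zeta$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\ww_\mu=\ww_\mu(\zeta)$, $\rho_\mu=\varrho(\mu,\zeta)$ and $x_\mu=\rho_\mu/\delta_\mu$. Then
\begin{equation}\label{eq:ratio}
\|\ww_\eta\ww_\mu^{-1}\|\ls(x_\eta/x_\mu)^a\,\Delta(\eta,\mu)^\kappa .
\end{equation}
Choose measurably an integer $i(\mu)\in[0,m]$ with $2^{-i(\mu)}\approx\rho_\mu$, and put $\Delta_\mu=\Delta(\mu,o_{i(\mu)})$. Since $\varrho(\mu,o_{i(\mu)})\ls\rho_\mu$, we have $\Delta_\mu\ls x_\mu$. Also $x_{o_j}\approx1$. Thus \eqref{eq:ratio} gives
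\begin{equation}\label{eq:toray}
\|\ww_{i(\mu)}\ww_\mu^{-1}\|\ls\Delta_\mu^{\kappa-a}.
\end{equation}

By \eqref{eq:toray} and \eqref{eq:schur}, $\|y\|_\zeta^2\ls\sum_j\|\ww_j^{-*}y\|^2$. The reverse estimate holds because the $o_j$ are separated and $\ww$ is moderate. So (1) follows from Lemma \ref{l:ray}.

The identity in (2) follows from $\sum\psi_j=1$. For the estimate, we apply Schur's test on $L^2(\tau)$ to
\[
\Omega(\mu,\eta)=\Big\|\sum_j\ww_\eta\psi_j(\ell)\ww_\mu^{-1}\ot k_{o_j}(\mu,\eta)^*\Big\|,
\]
which is the norm of the weighted kernel of $H_\zeta$.

We claim that if $k_{o_j}(\mu,\eta)\neq0$, then one of the following holds:
\begin{itemize}
\item[(I)] $\varrho(\eta,\mu)\ls\delta_\eta\leq\rho_\mu$;
\item[(II)] $\rho_\eta\ls\delta_\eta$, and $i(\eta)$ lies between $i(\mu)$ and $j$, up to a bounded error.
\end{itemize}
Both factors on the left of \eqref{eq:supp} are at least $\delta_\eta/2$, and the larger one is $\gtrsim\varrho(o_j,\mu)$. Hence
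\[
\delta_\eta\ls\varrho(o_j,\mu)\ls2^{-j}+\rho_\mu,\qquad\min\big(\varrho(o_j,\eta),\varrho(\eta,\mu)\big)\ls\delta_\eta .
\]
If $\varrho(o_j,\eta)\ls\delta_\eta$, then $2^{-j}\ls\delta_\eta$ and $\rho_\eta\ls\delta_\eta$, which gives (II). If $\varrho(\eta,\mu)\ls\delta_\eta$ and (I) fails, then $\rho_\mu<\delta_\eta$ and $\rho_\eta\ls\delta_\eta$, which again gives (II). This proves the claim. Note that condition (I) does not involve $j$.

Suppose that $(\mu,\eta)$ satisfies (I). Then $\rho_\eta\ls\rho_\mu$ and $\Delta(\mu,\eta)\approx\delta_\eta/\delta_\mu$, so $x_\eta/x_\mu\ls\Delta(\mu,\eta)^{-1}$. The operators $\psi_j(\ell)$ commute with the weights. By \eqref{eq:ratio} and Lemma \ref{l:ray},
\[
\Omega(\mu,\eta)\ls\Delta(\mu,\eta)^{\kappa-a}.
\]

For any other pair, (II) holds for each $j$ that contributes. In particular $\Delta_\eta\ls x_\eta\ls1$ if $\Omega(\mu,\eta)\neq0$. Factor
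\[
\ww_\eta\psi_j(\ell)\ww_\mu^{-1}=\big(\ww_\eta\ww_{i(\eta)}^{-1}\big)\big(\ww_{i(\eta)}\psi_j(\ell)\ww_{i(\mu)}^{-1}\big)\big(\ww_{i(\mu)}\ww_\mu^{-1}\big).
\]
Lemma \ref{l:ray} and \eqref{eq:toray} give
\[
\Omega(\mu,\eta)\ls\Delta_\eta^{\kappa-a}\;2^{-|i(\mu)-i(\eta)|/2}\;\Delta_\mu^{\kappa-a}.
\]
Since $a-\kappa>n$, \eqref{eq:schur} shows that both majorants have bounded integrals in each variable. This proves (2).
\end{proof}

\section{Analytic localization}\label{s:local}
\noindent\emph{Put $\sK=F\ot V$. Fix $l$ so large that Lemmas \ref{l:point} and \ref{l:free} hold, and that Lemma \ref{l:proj} applies with $\nu=\gamma$ to the weights $\vv$ and $\zeta\mapsto\ww_\mu(\zeta)$.}

\medskip

Regard $J$ as an operator $\sK\to L^2_\gamma(V)$, and let $Q=J^{-1}P_\gamma$ be its left inverse. For $\mu\in\bb$ consider the invertible operator
\[
\ww_\mu(S)=\big(Z_\mu(S)/\delta_\mu\big)^a\ot\uu_\mu
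\]
on $\sK$. With the norm $\|\ww_\mu(S)f\|$, the space $\sK$ is a free module localized at $\mu$. Put
\[
\|y\|_*=\sup\{|\langle y,f\rangle_\sK|:f\in\sK,\ \|f\|_{K_k}\leq1\}.
\]
Then $\mathscr Y=\{y\in\sK:\|y\|_*<\infty\}$ is the dual space of $K_k$. The point of the next lemma is that $J$ and $Q$ do not depend on $\mu$.

\begin{lemma}\label{l:retract}
For $y\in\sK$, $g\in L^2_\gamma(V)$ and $\mu\in\bb$,
\begin{gather*}
\|\ww_\mu^{-*}Q^*y\|_{L^2_\gamma}\approx\|\ww_\mu(S)^{-*}y\|,\qquad\|\vv^{-*}Q^*y\|_{L^2_\gamma}\approx\|y\|_*,\\
\|\ww_\mu(S)^{-*}J^*g\|\ls\|\ww_\mu^{-*}g\|_{L^2_\gamma}.
\end{gather*}
\end{lemma}
\begin{proof}
By Lemmas \ref{l:free} and \ref{l:point}, the norms $\|\ww_\mu(S)f\|$ and $\|f\|_{K_k}$ are equivalent to $\|wJf\|_{L^2_\gamma}$, with $w=\ww_\mu$ and $w=\vv$ respectively. By Lemma \ref{l:proj}, $JQ=P_\gamma$ is bounded for the norm $\|wg\|_{L^2_\gamma}$. Hence $J$ and $Q$ are bounded between the corresponding normed spaces. Pass to adjoints and use $J^*Q^*=1$.
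\end{proof}

We now tensor $\sK$ with weighted Bergman spaces of forms in $\mu$.

\begin{dfn}
For $0\leq q\leq n$, let $\cA^q$ be the Hilbert space of holomorphic $\sK$-valued $q$-forms $\omega$ on $\bb$ with
\[
\|\omega\|^2=\int_\bb\|\ww_\mu(S)^{-*}\omega(\mu)\|^2\,d\tau(\mu)<\infty .
\]
\end{dfn}

\begin{lemma}\label{l:Afree}
The operators $S_j^*$ act boundedly on $\cA^q$, and their adjoints make $\cA^q$ a free module. The map $d_\mu\colon\cA^q\to\cA^{q+1}$ is bounded and commutes with the $S_j^*$.
\end{lemma}
\begin{proof}
Let $E^q$ be the Hilbert space of holomorphic $V$-valued $q$-forms $\omega$ such that $\delta_\mu^a\uu_\mu^{-*}\omega(\mu)$ is square integrable for $\tau$. The operator $Z_\mu(S)^*=1-\sum\mu_jS_j^*$ is invertible and holomorphic in $\mu$. So $\omega\mapsto(Z_\mu(S)^*)^{-a}\omega$ is a unitary from $\cA^q$ onto $F\ot E^q$, and it commutes with the $S_j^*$.

By Lemma \ref{l:W} applied to $S$, the family $\ww_\mu(S)$ is moderate. The boundedness of $d_\mu$ therefore follows from the Cauchy estimates on Bergman balls of radius one.
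\end{proof}

\begin{theorem}\label{t:local}
The operators $S_j$ extend boundedly to $K_k$. The resulting Hilbert module has a free resolution of length $n$.
\end{theorem}
\begin{proof}
We show that the sequence
\begin{equation}\label{eq:derham}
0\to\mathscr Y\to\cA^0\xrightarrow{d_\mu}\cA^1\to\cdots\xrightarrow{d_\mu}\cA^n\to0
\end{equation}
is exact, where $\mathscr Y$ is included as the constant functions.

For $y\in\sK$, Lemma \ref{l:retract}, Fubini's theorem and Proposition \ref{p:poincare}(1) give
\[
\int_\bb\|\ww_\mu(S)^{-*}y\|^2d\tau(\mu)\approx\int_\bb\|(Q^*y)(\zeta)\|_\zeta^2\,\delta_\zeta^\gamma\,d\tau(\zeta)\approx\|\vv^{-*}Q^*y\|_{L^2_\gamma}^2\approx\|y\|_*^2 .
\]
So the kernel of $d_\mu$ in $\cA^0$ is $\mathscr Y$, with an equivalent norm.

Let $\omega\in\cA^q$ be closed, with $q\geq1$. The range of $Q^*$ consists of holomorphic functions, so evaluation at $\zeta$ is bounded on it. Thus $\omega_\zeta(\mu)=(Q^*\omega(\mu))(\zeta)$ is a closed holomorphic $V$-valued form in $\mu$. Put $\eta_\zeta=H_\zeta\omega_\zeta$, which is piecewise continuous in $\zeta$. By Proposition \ref{p:poincare}(2) and Lemma \ref{l:retract}, $d_\mu\eta_\zeta=\omega_\zeta$ and
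\[
\int_\bb\|\eta_\zeta\|_\zeta^2\,\delta_\zeta^\gamma\,d\tau(\zeta)\ls\int_\bb\|\omega_\zeta\|_\zeta^2\,\delta_\zeta^\gamma\,d\tau(\zeta)\ls\|\omega\|^2 .
\]
When $\mu$ stays in a compact set, $\ww_\mu(\zeta)$ and its inverse are bounded uniformly in $\zeta$. By the Cauchy estimates, $\eta$ is therefore a holomorphic form with values in $L^2_\gamma(V)$, and $d_\mu\eta=Q^*\omega$. Lemma \ref{l:retract} shows that $J^*\eta\in\cA^{q-1}$. Finally $d_\mu J^*\eta=J^*Q^*\omega=\omega$. This proves that \eqref{eq:derham} is exact.

All maps in \eqref{eq:derham} commute with the $S_j^*$. In particular $S_j^*$ is bounded on $\mathscr Y$, so $S_j$ is bounded on $K_k$. The adjoint of \eqref{eq:derham} is an exact sequence of module maps
\[
0\to F\ot E^n\to\cdots\to F\ot E^0\to K_k\to0 .\qedhere
\]
\end{proof}

\section{The syzygy theorem}\label{s:main}
The results of the introduction can now be assembled.

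\begin{proof}[Proof of Theorem \ref{t:steps}]
The maps in Theorem \ref{t:koszul} commute with the coordinate functions on polynomials. By Theorem \ref{t:local} they are module maps, and each $K_k$ with $k\geq2$ has a free resolution of length $n$. Splice the sequence of Theorem \ref{t:koszul} with the exact sequence
\begin{equation}\label{eq:first}
0\to K_1\to F\ot\cD\to F\ot\cD_*\to\sH\to0
\end{equation}
of Theorem \ref{t:char}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $n=1$, the sequence \eqref{eq:first} has $K_1=0$, since $\Theta$ is an isometry in the Sz.-Nagy--Foias model. Let $n\geq2$, and let $\sM_k$ be the image of $K_{k+1}$ in $K_k$. Then $\sM_{n-1}\cong K_n$ and $\sM_1=K_1$. For $2\leq k\leq n-1$ we have exact sequences
\[
0\to\sM_k\to K_k\to\sM_{k-1}\to0 .
\]
By Lemma \ref{l:hom}(2) and descending induction, $\sM_k$ has a free resolution of length at most $2n-1-k$. So $K_1$ has one of length at most $2n-2$. Splicing it with \eqref{eq:first} gives a free resolution of $\sH$ of length at most $2n$.
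\end{proof}

\begin{proof}[Proof of Corollary \ref{c:split}]
By Lemma \ref{l:hom}(1), Schanuel's lemma holds for free resolutions. Comparison with the resolution of Theorem \ref{t:main} shows that $\Ran\Theta_{2n}$ is a direct summand of a free module. Hence $\Theta_{2n}\colon F_{2n}\to\Ran\Theta_{2n}$ has a right inverse that is a module map, and $\Ran\Theta_{2n+1}=\Ker\Theta_{2n}$ is a direct summand of $F_{2n}$. The same argument then applies to $\Theta_{2n+1}$, and so on. For $j>2n$, let $\Psi_j$ be the projection of $F_{j-1}$ onto $\Ran\Theta_j$, followed by a right inverse of $\Theta_j$.
\end{proof}

\begin{remark}
The Koszul homology of a free module at the origin is concentrated in degree zero. So a module with a free resolution of length $p$ has no Koszul homology above degree $p$. The module $\cc$ with $T=0$ has homology in degree $n$. For $n\geq2$, the best uniform bound for the length therefore lies between $n$ and $2n$. We do not determine it.
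\end{remark}

\section{Examples}\label{s:ex}
\subsection{Invariant subspaces}
The restriction of $S\ot1$ to a closed invariant subspace of $F\ot E$ is a pure row contraction. Theorem \ref{t:main} thus extends the Beurling--Lax--Halmos theorem in the following way.

\begin{cor}
For every closed invariant subspace $\sM\subset F\ot E$ there is an exact sequence of multipliers
\[
0\to F\ot E_{2n}\to\cdots\to F\ot E_0\to F\ot E
\]
whose last map has range $\sM$.
\end{cor}

\subsection{Bergman spaces}
Let $\Omega\subset\bb$ be a nonempty open set. The coordinate functions act on $L^2(\Omega)$ as a row contraction, which is pure because $|z|^{2m}\to0$ pointwise on $\Omega$. The Bergman space is a closed submodule, so we obtain the following.

\begin{cor}
The Bergman space of $\Omega$ has an exact free resolution of length at most $2n$. No pseudoconvexity or boundary regularity is required, and $\pa\Omega$ may meet the sphere.
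\end{cor}

\end{document}
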